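\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\def\q{{/\!/}}
\def\fa{{\mathfrak a}}
\def\fd{{\mathfrak d}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}
\def\bG{{\mathbf G}}
\def\bS{{\mathbf S}}
\def\bB{{\mathbf B}}
\def\tr{{\rm tr}}
\def\Hom{{\rm Hom}}
\def\vol{{\rm vol}}
\def\covol{{\rm covol}}
\def\dist{{\rm dist}}
\def\el{{\rm ell}}
\def\rs{{\rm rs}}
\def\geom{{\rm geom}}
\def\spec{{\rm spec}}

\begin{document}
\title[The local trace formula]{Extended quotients and the local trace formula
over a local field of arbitrary characteristic}
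\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field $F$.
We prove Arthur's local trace formula for $G$, with no condition on the
characteristic of $F$. The spectral side is an integral over extended quotients
of compact tori. The geometric side converges absolutely for all Schwartz functions,
although it may involve infinitely many classes of maximal tori.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be the group of rational points of a connected reductive group over a
non-archimedean local field $F$. A pair of test functions $f=(f_1,f_2)$ acts on
$L^2(G)$ by
\[
R(f)\psi(x)=\int_G\int_G f_1(g_1)f_2(g_2)\,\psi(g_1^{-1}xg_2)\,dg_1\,dg_2 .
\]
This operator is seldom of trace class. The \emph{local trace formula} computes a
regularized trace in two ways, once with weighted orbital integrals and once with
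weighted characters. It was suggested by Kazhdan, and Arthur \cite{Art2} proved it
for $F$ of characteristic zero. In this article we prove it for every $F$ and every $G$.

We write the spectral side in the notation of Aubert, Baum, Plymen and Solleveld \cite{ABPS}.
When a series of representations is governed by a torus $T$ and a finite group
$\Gamma$, they replace $T/\Gamma$ by the \emph{extended quotient}
\[
T\q\Gamma=\{(w,t)\in\Gamma\times T : wt=t\}/\Gamma ,
\]
and they work with one family of induced representations over each fixed locus $T^w$.
They use this to parametrize the principal series. Spaces of the same form appear in the trace formula.
A discrete series representation of a Levi subgroup determines a compact torus $T^\fd$
and a finite group $W^\fd$, and we show that the regularized trace of $R(f)$
concentrates on the spaces $T^\fd\q W^\fd$. The result is the identity
\[
\sum_{M}\frac{|W^M|}{|W|}(-1)^{r_M}\int_{\Gamma_\el(M)}J_M(\gamma,f)\,d\gamma
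\;=\;\sum_\fd\int_{T^\fd\q W^\fd}(-1)^{r_{L(w)}}J(w,t,f)
\]
for all $f_1,f_2$ in the Harish-Chandra--Schwartz space, see Theorem \ref{thm:main}.
Here $J_M(\gamma,f)$ is Arthur's weighted orbital integral and $J(w,t,f)$ is a weighted
character. For groups with compact centre we deduce the orthogonality relations for
discrete series characters on the elliptic set, see Corollary \ref{cor:orth}.

The obstacle in positive characteristic lies on the geometric side. Arthur treats one
maximal torus at a time, with estimates of Harish-Chandra \cite{HC1}. In small
characteristic there can be infinitely many conjugacy classes of maximal tori.
Moreover, if $D$ is the Weyl discriminant, then $|D|^{-1/2}$ can fail to be locally
integrable, already on ${\rm GL}_2$, see \cite[\S 1.2]{AGKS1}. So even the convergence
of the left hand side is in question.

We do not estimate individual orbital integrals. Instead we let $G$ act on its flag
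variety and integrate first over the elements that carry one given flag to another.
These form a coset of a minimal parabolic subgroup, and on such a coset $|D|$ is rarely
small. This gives Theorem \ref{thm:tail}, which deals with all tori at once. Since
\cite{Art2} assumes characteristic zero throughout, we also derive the spectral side
in full. With a smooth truncation it follows from the Plancherel theorem and from an
elementary fixed point formula on a torus, Lemma \ref{lem:fixed}. The harmonic analysis
that we need is taken from \cite{Wal}, which is valid in every characteristic.

The closest earlier results in positive characteristic concern the local integrability
of orbital integrals, their Fourier transforms, and characters. The case of sufficiently
large characteristic is treated in \cite{CGH}, and \cite{Tsa} assumes, among other things,
that the characteristic is prime to the order of the Weyl group. Estimates that are uniform
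in the torus were obtained for ${\rm GL}_n$ in \cite{AGKS1,AGKS2,AAGKS1}, and for unitary
groups in odd characteristic in \cite{AAGKS2}. We know of no earlier proof of the local
trace formula for general $G$ in small characteristic. What we prove is the non-invariant
formula of \cite{Art2}; the invariant and twisted versions are not considered here.

Several ingredients are adapted from elsewhere. The majorization on the flag variety
follows Herz \cite{Her}. Lemma \ref{lem:conj} is a uniform version of
\cite[Theorem 18]{HC1}, proved with the norms of \cite[\S 18]{Kot}. Families indexed
by chambers are due to Arthur \cite{Art1}, and we handle them as piecewise polynomials,
as in \cite{Bri}. Our view of wave packets is that of the scattering theory in \cite{SaVe}.

\section{Extended quotient}
\label{sec:ext}

Let $\Lambda$ be a lattice in a Euclidean space $\fa$ of dimension $n$. Let
$T=\Hom(\Lambda,{\rm U}(1))$, with Haar measure $dt$ of mass one. Each
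$\lambda\in i\fa^*$ gives a point $e^\lambda\in T$. Suppose that a finite group $\Gamma$
acts on $T$ by affine maps, and that the linear part $\dot w$ of each $w\in\Gamma$ comes
from an isometry of $\fa$ which preserves $\Lambda$. Let $\fa^w$ be the fixed space of
$\dot w$, let $\fa_w$ be its orthogonal complement, and put
\[
d(w)=\big|\det(1-\dot w\mid \fa_w)\big| .
\]
The fixed locus $T^w$ is a finite, possibly empty, union of sets
$\{t_0e^{2\pi i\nu}:\nu\in(\fa^w)^*\}$. Let $d_wt$ be the measure on $T^w$ which is locally
Lebesgue measure in $\nu$. A function $\Phi$ on $T\q\Gamma$ is integrated by the rule
\begin{equation}\label{eq:measure}
\int_{T\q\Gamma}\Phi=\frac1{|\Gamma|}\sum_{w\in\Gamma}\frac1{d(w)}\int_{T^w}\Phi(w,t)\,d_wt .
\end{equation}
We write $O(N^{-\infty})$ for a quantity that is $O(N^{-j})$ for every $j$.

\begin{lem}\label{lem:fixed}
Let $b\in C^\infty(T)$ and $\psi\in C_c^\infty(\fa)$. Suppose that the derivatives of $\psi$
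along $\fa_w$ vanish near $\fa^w$. Then, as $N\to\infty$,
\begin{multline*}
\sum_{H\in\Lambda}\psi(H/N)\int_T b(t)\,(wt)(H)\,t(-H)\,dt\\
=\frac{N^{\dim\fa^w}}{d(w)}\int_{T^w}b(t)\,d_wt\int_{\fa^w}\psi(h)\,dh+O(N^{-\infty}).
\end{multline*}
\end{lem}
\begin{proof}
Put $\check\psi(\xi)=\int_\fa\psi(h)e^{2\pi i\xi(h)}dh$. By Poisson summation
\[
\sum\nolimits_H\psi(H/N)\,(wt)(H)\,t(-H)=\covol(\Lambda)^{-1}N^n\sum\nolimits_\xi\check\psi(N\xi),
\]
where $\xi$ runs through the solutions of $e^{2\pi i\xi}=t^{-1}\cdot wt$. Outside a fixed
neighbourhood of $T^w$ this is $O(N^{-\infty})$. In a small tubular neighbourhood write
$t=t_0e^{2\pi i\nu}$ with $t_0\in T^w$ and $\nu\in\fa_w^*$. Then
$dt=\covol(\Lambda)\,d_wt_0\,d\nu$, and only $\xi=(\dot w-1)\nu$ contributes. After rescaling
$\nu$ we obtain, up to $O(N^{-\infty})$,
\[
N^{\dim\fa^w}\int_{T^w}\int_{\fa_w^*}b(t_0e^{2\pi i\nu/N})\,\check\psi((\dot w-1)\nu)\,d\nu\,d_wt_0 .
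\]
As $\check\psi$ is a Schwartz function, we may expand $b$ in powers of $\nu/N$ to any order.
For a homogeneous polynomial $p$ on $\fa_w^*$, Fourier inversion shows that
$\int_{\fa_w^*}p\,\check\psi$ is a multiple of $\int_{\fa^w}p(\partial)\psi$. This vanishes if
$\deg p>0$. The term of degree zero gives the stated expression.
\end{proof}

\section{A smooth truncation}

\subsection{Notation}
Write $G=\bG(F)$ and fix a Haar measure on $G$. Fix a minimal Levi subgroup $M_0$, with Weyl
group $W$. Let $K$ be the maximal compact subgroup which fixes a special point in the
corresponding apartment. Integrals over $K$ use the measure of mass one. Let $\cL$ be the set
of Levi subgroups containing $M_0$. For $M\in\cL$ let $W^M$ be its Weyl group and $A_M$ its
maximal split central torus. Let $\cF(M)$ be the set of parabolic subgroups containing $M$, and
$\cP(M)$ the set of those with Levi factor $M$. When we write $Q=LU$, we mean that $L\in\cL$
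and that $U$ is the unipotent radical. The opposite group is $\bar Q=L\bar U$.

Put $\fa_M=\Hom(X^*(M),\R)$ and define $H_M:M\to\fa_M$ by
\[
\langle\xi,H_M(m)\rangle=-\log|\xi(m)| .
\]
The sign is opposite to that in \cite{Art2}. For $P=MU$ put $H_P(muk)=H_M(m)$, where $k\in K$.
We abbreviate the index $M_0$ to $0$. Fix a $W$-invariant inner product on $\fa_0$. Then
$\fa_M$ is a subspace of $\fa_0$, with orthogonal projection $h\mapsto h_M$ and with Lebesgue
measure. For $L\supset M$ let $\fa_M^L$ be the orthogonal complement of $\fa_L$ in $\fa_M$. Put
\[
r_M=\dim\fa_M^G,\qquad z=\dim\fa_G .
\]
The measure on $A_M$ is normalized by $\vol(A_M\cap K)=\covol(H_M(A_M))$.

For $h\in\fa_0$ let $Q(h)$ be the parabolic subgroup whose roots are those with
$\alpha(h)\ge0$. The closed chamber of $P\in\cP(M)$ is
$\fa_P^+=\{h\in\fa_M:Q(h)\supset P\}$. For $Q=LU$ let $d_Q(h)$ be the minimum of $\alpha(h)$
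over the roots $\alpha$ in $U$, with $d_G=\infty$. Then
\begin{equation}\label{eq:star}
d_Q(h)>0\iff Q\supset Q(h).
\end{equation}
In particular $\{d_Q>0\}$ and $\{d_{Q'}>0\}$ are disjoint if $Q,Q'$ are conjugate and distinct.

Fix a closed embedding $\bG\subset{\rm SL}_d$ such that $K$ consists of integral matrices, and
put $\ell(g)=1+\log\max|g_{ij}|$ for $g\in\bG(\bar F)$. We write $a\ll b$ for $a\le Cb$. The
positive constant $C$ may change from line to line, but it never depends on a varying maximal
torus. We use freely the standard inequalities $\ell(xy)\le\ell(x)+\ell(y)$,
$\ell(x^{-1})\ll\ell(x)$, $\|H_P(x)\|\ll\ell(x)$ and $\ell(m)+\ell(u)\ll\ell(mu)$ for
$mu\in MU$. On $M_0$ the function $\ell$ is comparable with $1+\|H_0\|$.

We have $G=KM_0K$, and $KmK$ determines the orbit $WH_0(m)$. The triangle inequality for the
Cartan projection says that, for $m,m'\in M_0$,
\begin{equation}\label{eq:cartan}
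xmy\in Km'K\ \Longrightarrow\ \dist(H_0(m),WH_0(m'))\ll\ell(x)+\ell(y).
\end{equation}
Let $\Xi=\Xi^G$ be Harish-Chandra's function. By \cite[\S II.1]{Wal},
\begin{equation}\label{eq:Xi}
\delta_{P_0}(m)^{1/2}\ll\Xi(m)\ll\delta_{P_0}(m)^{1/2}\ell(m)^C,\qquad
\int_{\ell(x)\le R}\Xi(x)^2dx\ll R^C
\end{equation}
for $R\ge1$, $P_0\in\cP(M_0)$ and $m\in M_0$ with $H_0(m)\in\fa_{P_0}^+$. The Schwartz space
$\cC(G)$ consists of the functions $\psi$ which are bi-invariant under some open subgroup and
for which all the norms $\|\psi\|_j=\sup|\psi|\,\Xi^{-1}\ell^j$ are finite.

\subsection{The cut-off function}
Fix a regular $h_0\in\fa_0^G$ and let $\Pi$ be the sum of $\fa_G$ and the convex hull of $Wh_0$.
For a maximal proper $Q=LU\in\cF(M_0)$ let $\varpi_Q$ be the unit vector in
$\fa_L^G\cap\fa_Q^+$. Then $\Pi$ is defined by inequalities
$\langle\varpi_Q,h\rangle\le\tau_Q$ with $\tau_Q>0$. Choose $\epsilon>0$ so small that:
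\begin{itemize}
\item[(i)] if $h\in\Pi$ and $\langle\varpi_Q,h\rangle\ge\tau_Q-2\epsilon$, then $d_Q(h)>0$;
\item[(ii)] if $P\in\cP(M)$, $h\in\fa_M$ and $|\langle\varpi_Q,h\rangle-\tau_Q|\le\epsilon$ for
all maximal $Q\supset P$, then $d_P(h)>0$.
\end{itemize}
By compactness modulo $\fa_G$, it suffices to check these for $\epsilon=0$. In (i), the facet
of $\Pi$ belonging to $Q$ is the convex hull of the points $wh_0$ with $d_Q(wh_0)>0$. In (ii),
$h$ is the average of the points $wh_0$ with $d_P(wh_0)>0$.

Choose a smooth $\beta:\R\to[0,1]$ which is $1$ on $(-\infty,-\epsilon]$ and $0$ on
$[0,\infty)$. Choose $\beta_0\ge0$ in $C_c^\infty(\fa_G)$ with integral $1$. Define a smooth,
compactly supported, $W$-invariant function on $\fa_0$ by
\[
\varphi(h)=\beta_0(h_G)\prod_{Q\text{ maximal}}\beta(\langle\varpi_Q,h\rangle-\tau_Q).
\]

\begin{lem}\label{lem:phi}
\begin{enumerate}
\item If $Q(h)=LU$, then near $h$ the function $\varphi$ factors through the projection to $\fa_L$.
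\item There is $\eta>0$ with the following property. For every $h\in\fa_0$ there is $Q=LU$ such
that, on the ball of radius $\eta$ about $h$, we have $d_Q\ge\eta$ and $\varphi$ factors through
the projection to $\fa_L$.
\item On $\fa_P^+$, the factors of $\varphi$ with $Q\not\supset P$ may be omitted.
\end{enumerate}
\end{lem}
\begin{proof}
If $h\notin\Pi$, then $\varphi=0$ near $h$. If $h\in\Pi$, then by (i) and \eqref{eq:star} the
factors with $Q\not\supset Q(h)$ equal $1$ near $h$. The other factors have $\varpi_Q\in\fa_L$.
This proves (1), and also (3) for $h\in\Pi$. If $h\in\fa_P^+\setminus\Pi$, then $sh$ lies on a
facet of $\Pi$ for some $s\in(0,1)$. That facet belongs to some $Q\supset Q(h)\supset P$, and the
factor of this $Q$ vanishes at $h$. So (3) holds. Part (2) follows from (1) by compactness if $h$
is within distance $1$ of the support of $\varphi$. For other $h$ take $Q=G$.
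\end{proof}

For $N\ge1$ define $u_N\in C_c^\infty(K\backslash G/K)$ by $u_N(kmk')=\varphi(H_0(m)/N)$. For
$f_1,f_2\in C_c^\infty(G)$, the \emph{truncated trace} is
\begin{equation}\label{eq:JN}
J^N(f)=\tr\big(R(f)u_N\big)=\int_G u_N(x)\int_G f_1(g)f_2(x^{-1}gx)\,dg\,dx .
\end{equation}
We will expand it in powers of $N$ in two ways, and compare the coefficients of $N^z$.

\subsection{Families}
A \emph{$(G,M)$-family} is a collection $c=(c_P)_{P\in\cP(M)}$ of smooth functions on $i\fa_M^*$
such that $c_P=c_{P'}$ on $i\fa_L^*$ whenever $P,P'$ are adjacent along the wall $\fa_L$. The
values may lie in any finite dimensional vector space. For $L\supset M$, restriction to
$i\fa_L^*$ gives a $(G,L)$-family: $c_Q$ is the restriction of $c_P$ for any $P\subset Q$.

Let $c_P^{(j)}$ be the term of degree $j$ in the Taylor series of $c_P$ at $0$. We also regard it
as a differential operator on $\fa_M$, the linear form $\lambda\mapsto\lambda(Z)$ acting as
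$\partial_Z$. The vectors $\varpi_Q$ with $Q\supset P$ form a basis of $\fa_M^G$. Let $(n_Q)$ be
the dual basis, which consists of positive multiples of the simple coroots of $P$, and put
\[
\theta_P(\lambda)=\covol\Big(\sum\nolimits_Q\Z n_Q\Big)^{-1}\prod\nolimits_Q\lambda(n_Q).
\]
In $\sum_Pc_P^{(j)}/\theta_P$ the poles of adjacent chambers cancel, so this sum is a polynomial
of degree $j-r_M$, see \cite[\S 6]{Art1}. It vanishes for $j<r_M$, and for $j=r_M$ it is the constant
\[
c_M=\lim_{\lambda\to0}\sum\nolimits_{P\in\cP(M)}c_P(\lambda)/\theta_P(\lambda).
\]
The restricted family gives in the same way a constant $c_L$ for each $L\supset M$.

\begin{lem}\label{lem:family}
There is a function $c^{(j)}\cdot\varphi\in C_c^\infty(\fa_M)$ which equals
$c_P^{(j)}(\partial)\varphi$ on each $\fa_P^+$. For $L\supset M$, its derivatives along $\fa_M^L$
vanish near $\fa_L$, and
\[
\int_{\fa_L}c^{(r_L)}\cdot\varphi=(-1)^{r_L}c_L .
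\]
\end{lem}
\begin{proof}
Let $h\in\fa_M$ and $Q(h)=L'U'$. The chambers containing $h$ are those with $P\subset Q(h)$, and
for them the $c_P$ have the same restriction to $i\fa_{L'}^*$. By Lemma \ref{lem:phi}.(1), near
$h$ the function $c_P^{(j)}(\partial)\varphi$ depends only on this restriction, and it factors
through $\fa_{L'}$. If $h\in\fa_L$, then $L'\supset L$. This proves the first assertions, and it
reduces the last one to the case $L=M$.

Identify $\fa_M^*$ with $\fa_M$. Then $c^{(r_M)}$ is a continuous piecewise polynomial function of
degree $r_M$, and both sides of the formula are linear in it. Both vanish on the product of a
linear form with a piecewise polynomial of degree $r_M-1$: on the left we integrate a derivative,
and on the right we use the vanishing for $j<r_M$.

For maximal $Q\in\cF(M)$ let $y_Q$ be the piecewise linear function which equals $n_Q$ on the
chambers $P\subset Q$ and $0$ elsewhere. The $y_Q$ and the linear forms generate the algebra of
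continuous piecewise polynomials. Indeed, on a chamber, the coefficient of a monomial in the $n_Q$
is determined by the restriction to the face spanned by $\fa_G$ and the $\varpi_Q$ that occur. So
it is the same for all chambers containing that face. Suppose that a monomial in the $y_Q$ is
nonzero on the chamber $P$ and divisible by $y_Q^2$. The linear form $n_Q$ of that chamber equals
$y_Q$ plus a combination of the $y_{Q'}$ with $Q'\not\supset P$. Hence, modulo multiples of linear
forms, our monomial is a combination of monomials with more distinct factors.

This leaves the squarefree monomials of degree $r_M$. Such a monomial is $\prod_{Q\supset P}n_Q$
on one chamber $P$ and zero elsewhere. By Lemma \ref{lem:phi}.(3) and (ii), the integral is then
\[
\int_{\fa_M}\beta_0(h_G)\prod_{Q\supset P}\beta'(\langle\varpi_Q,h\rangle-\tau_Q)\,dh
=(-1)^{r_M}\covol\Big(\sum\nolimits_Q\Z n_Q\Big)=(-1)^{r_M}c_M . \qedhere
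\]
\end{proof}

\section{Elements with small discriminant}

Let $D\in F[\bG]$ be the Weyl discriminant. It is invariant under conjugation, and on a maximal
torus it equals $\prod_\alpha(1-\alpha)$. The set $\bG_\rs=\{D\ne0\}$ consists of the regular
semisimple elements. Put
\[
\nu(g)=\max(0,-\log|D(g)|).
\]
Fix $P_0=\mathbf P_0(F)\in\cP(M_0)$, and normalize its left Haar measure $dp$ by $dg=dp\,dk$.

\begin{lem}\label{lem:sublevel}
There is $\kappa>0$ such that, for all $g\in G$ and $\varepsilon>0$,
\[
\vol\{p\in P_0\cap K:|D(gp)|\le\varepsilon\}\ll e^{C\ell(g)}\varepsilon^\kappa .
\]
\end{lem}
\begin{proof}
First we check that $D$ does not vanish identically on $g\mathbf P_0$, for any $g\in\bG(\bar F)$;
compare \cite{ElGo}. Over $\bar F$, choose a Borel subgroup $\bB\subset\mathbf P_0$, a maximal
torus $\bS\subset\bB$ and the opposite unipotent group $\mathbf U^-$. The closure of $\bB g\bB$
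contains $\bB$, so $\bB g\bB$ meets the open set $\mathbf U^-\bB$. Thus it contains $\bS u$ for
some $u\in\mathbf U^-$, and $D(su)=D(s)\neq0$ for regular $s\in\bS$. Every element of $\bB g\bB$
is conjugate to an element of $g\bB$, which proves the claim.

Write $D(gp)=\sum_ia_i(g)b_i(p)$ with $a_i\in F[\bG]$ and with linearly independent
$b_i\in F[\mathbf P_0]$. The $a_i$ have no common zero over $\bar F$, so they generate the unit
ideal. Hence $\max_i|a_i(g)|\ge e^{-C\ell(g)}$. It now suffices to prove
\[
\vol\big\{p\in P_0\cap K:\big|\textstyle\sum_ia_ib_i(p)\big|\le\varepsilon\big\}\ll\varepsilon^\kappa
\]
uniformly for vectors $a$ over $F$ with $\max|a_i|=1$. By compactness we may work near one point
$(a_0,p_0)$.

The function $\sum a_{0,i}b_i$ is nonzero on the smooth connected variety $\mathbf P_0$, so its
Taylor series at $p_0$ is nonzero. Choose analytic coordinates $y_1,y_2,\dots$ at $p_0$ such that
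this series does not vanish identically on the $y_1$-axis. By the Weierstrass preparation theorem
\cite[\S 2.3]{Igu}, near $(a_0,p_0)$ the function $\sum a_ib_i(p)$ is a unit times a monic
polynomial in $y_1$, say of degree $e$. The case $e=0$ is trivial. Otherwise, if such a polynomial
has absolute value at most $\varepsilon$ at $y_1\in F$, then $y_1$ is within $\varepsilon^{1/e}$
of one of its roots in $\bar F$. These $y_1$ lie in $e$ balls of $F$ of radius
$\varepsilon^{1/e}$. Fubini's theorem completes the proof.
\end{proof}

The next estimate replaces Harish-Chandra's bounds for orbital integrals.

\begin{thm}\label{thm:tail}
For all $R\ge1$, $n\ge0$ and $x\in G$,
\[
\int_{\ell(g)\le R,\ \nu(g)\ge n}\Xi(g)\,\Xi(x^{-1}gx)\,dg\ \ll\
R^C\min(1,e^{CR-\kappa n})\,\Xi(x)^2 .
\]
\end{thm}
\begin{proof}
Let $\psi$ be $\Xi$ times the characteristic function of the domain of integration. Let
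$\phi(pk)=\delta_{P_0}(p)^{1/2}$ be the spherical vector in the representation unitarily induced
from the trivial character of $P_0$, and put $\phi_x(y)=\phi(yx)$. Then $\phi_x>0$,
\[
\int_K\phi_x(k)\,dk=\Xi(x)\qquad\text{and}\qquad\int_K\phi_x(kg)\phi_x(k)\,dk=\Xi(x^{-1}gx).
\]
After the substitution $kg=pk'$, the integral in the theorem becomes
\[
\int_K\int_K\phi_x(k)\phi_x(k')\Big(\int_{P_0}\psi(k^{-1}pk')\,\delta_{P_0}(p)^{1/2}dp\Big)dk\,dk'.
\]
So it suffices to bound the inner integral by a multiple of $R^C\min(1,e^{CR-\kappa n})$. Without
the condition on $\nu$, it would be
\[
\int_{\ell(p)\le R}\Xi(p)\delta_{P_0}(p)^{1/2}dp=\int_{\ell(g)\le R}\Xi(g)\phi(g)\,dg
=\int_{\ell(g)\le R}\Xi(g)^2dg\ll R^C .
\]
The functions $\ell,\Xi,\delta_{P_0}$ are constant on the cosets $p(P_0\cap K)$, and
$D(k^{-1}pk')=D(k'k^{-1}p)$. By Lemma \ref{lem:sublevel}, the condition $\nu\ge n$ holds on a
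proportion $\ll e^{CR-\kappa n}$ of each coset with $\ell(p)\le R$.
\end{proof}

An element $\gamma\in M\cap G_\rs$ is \emph{elliptic in $M$} if $A_M$ is the maximal split
subtorus of its connected centralizer.

\begin{lem}\label{lem:conj}
Let $\gamma$ be elliptic in $M$ and let $x\in G$. Then there is $a\in A_M$ with
\[
\ell(ax)\ll R:=\ell(\gamma)+\ell(x^{-1}\gamma x)+\nu(\gamma).
\]
\end{lem}
\begin{proof}
Fix a maximal torus $\bS$ over $\bar F$. We claim that each $g\in\bG_\rs(\bar F)$ lies in
$y\bS y^{-1}$ for some $y\in\bG(\bar F)$ with $\ell(y)\ll R':=\ell(g)+\nu(g)$. The morphism
$\bG/\bS\times\bS_\rs\to\bG_\rs$ is a finite \'etale cover. Let $(\bar y,s)$ be a point above $g$.
Any given regular function on the affine variety $\bG/\bS$ is integral over $\bar F[\bG][1/D]$, so
its absolute value at $\bar y$ is at most $e^{CR'}$. The torsor $\bG\to\bG/\bS$ has sections over
finitely many principal open sets $\{b_i\ne0\}$ which cover $\bG/\bS$. The $b_i$ generate the unit
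ideal, so $|b_i(\bar y)|\ge e^{-CR'}$ for some $i$. The corresponding section gives the required $y$.

Apply this to $\gamma$ and $x^{-1}\gamma x$, obtaining $y_1$ and $y_2$. Then $y_1^{-1}xy_2$
normalizes $\bS$. After multiplying $y_2$ by one of finitely many fixed elements, we may assume
that $y_1^{-1}xy_2\in\bS$. Let $\mathbf T=y_1\bS y_1^{-1}$, the connected centralizer of $\gamma$.
We have shown that
\[
x=\tau y\quad\text{with}\quad\tau\in\mathbf T(\bar F),\quad y=y_1y_2^{-1},\quad\ell(y)\ll R .
\]
Define $H:\mathbf T(\bar F)\to X_*(\mathbf T)\otimes\R$ by
$\langle\xi,H(s)\rangle=-\log|\xi(s)|$. On the target we use the norm
$\max_\xi|\langle\xi,\cdot\rangle|$, where $\xi$ runs through the weights of $\mathbf T$ on
$\bar F^d$. Comparing eigenvalues with matrix entries, and conjugating by $y_1$, we find
\[
\|H(s)\|\ll\ell(s)\ll\|H(s)\|+R\qquad(s\in\mathbf T(\bar F)).
\]
Every $\theta\in{\rm Aut}(\bar F/F)$ fixes $x$, so $\theta(\tau)^{-1}\tau=\theta(y)y^{-1}$. Hence
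$\|\theta H(\tau)-H(\tau)\|\ll R$. Averaging over the finite orbit of $H(\tau)$, we see that
$H(\tau)$ is within $O(R)$ of the Galois-fixed subspace. This subspace is $\fa_M$, because
$\gamma$ is elliptic. The norm on $\fa_M$ and the lattice $H_M(A_M)$ do not depend on $\mathbf T$.
So there is $a\in A_M$ with $\|H(a\tau)\|\ll R$, and then $\ell(ax)\ll R$.
\end{proof}

\section{The geometric expansion}

Let $M\in\cL$. Choose representatives $\cT$ for the $M$-conjugacy classes of elliptic maximal tori
of $M$, and let $\Gamma_\el(M)$ be the disjoint union of the sets $\cT\cap G_\rs$. On $\cT$, let
$d\gamma$ be $|N_M(\cT)/\cT|^{-1}$ times the Haar measure with $\vol(\cT/A_M)=1$. Put
\[
\cX_M=\Gamma_\el(M)\times(A_M\backslash G)^2,\qquad d\mu=|D(\gamma)|\,d\gamma\,dx_1\,dx_2 .
\]
For a point $(\gamma,x_1,x_2)$ of $\cX_M$ we write
\[
g_i=x_i^{-1}\gamma x_i,\qquad\varrho=\ell(g_1)+\ell(g_2)+\nu(\gamma).
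\]
The Weyl integration formula holds in every characteristic, with a countable sum over tori. Indeed,
$G_\rs$ has a null complement, and the maps $\cT\backslash G\times(\cT\cap G_\rs)\to G$ are
\'etale with Jacobian $|D|$. For $\Phi$ nonnegative or integrable on $G\times G$, it gives
\begin{equation}\label{eq:weyl}
\int_G\int_G\Phi(g,x)\,dg\,dx=\sum_{M\in\cL}\frac{|W^M|}{|W|}\int_{\cX_M}\int_{A_M}
\Phi(g_1,x_1^{-1}ax_2)\,da\,d\mu .
\end{equation}

Let $x_1=m^{-1}uk$ be an Iwasawa decomposition for some $P\in\cP(M)$. Then $m\gamma m^{-1}$ is the
Levi component of $kg_1k^{-1}$, so $\ell(m\gamma m^{-1})\ll\varrho$. By Lemma \ref{lem:conj} there
are $a_1,a_2\in A_M$ with
\begin{equation}\label{eq:moderate}
\ell(a_1mx_1)+\ell(a_2mx_2)\ll\varrho .
\end{equation}

\begin{thm}\label{thm:conv}
For every $j\ge0$ there is $j'$ such that, for all $f_1,f_2\in\cC(G)$,
\[
\int_{\cX_M}|f_1(g_1)f_2(g_2)|\,\varrho^j\,d\mu\ll\|f_1\|_{j'}\|f_2\|_{j'} .
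\]
\end{thm}
\begin{proof}
For integers $R\ge1$ and $n\ge0$, let $\cX(R,n)$ be the set where $R-1<\max_i\ell(g_i)\le R$ and
$n\le\nu(\gamma)<n+1$. At a point of this set, \eqref{eq:moderate} shows that
$\ell(x_1^{-1}ax_2)\le C(R+n)$ for all $a$ in some coset of $A_M\cap K$. By \eqref{eq:weyl},
Theorem \ref{thm:tail} and \eqref{eq:Xi},
\begin{align*}
\int_{\cX(R,n)}\Xi(g_1)\Xi(g_2)\,d\mu
&\ll\int_{\ell(x)\le C(R+n)}\int_{\ell(g)\le R,\ \nu(g)\ge n}\Xi(g)\Xi(x^{-1}gx)\,dg\,dx\\
&\ll(R+n)^C\min(1,e^{CR-\kappa n}).
\end{align*}
Multiply by $(R+n)^j$ and sum over $n$. The result is bounded by a polynomial in $R$. On
$\cX(R,n)$ we have $|f_1(g_1)f_2(g_2)|\ll\|f_1\|_{j'}\|f_2\|_{j'}R^{-j'}\Xi(g_1)\Xi(g_2)$. So the
sum over $R$ converges for large $j'$.
\end{proof}

For $x_1,x_2\in G$ and $P\in\cP(M)$ put $Y_P=H_P(x_2)-H_{\bar P}(x_1)$. Then
$c_P(\lambda)=e^{\lambda(Y_P)}$ is a $(G,M)$-family. Arthur's weight is
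$v_M(x_1,x_2)=c_M$, the volume of the convex hull of the points $Y_P$. We also put
\[
\omega_j(x_1,x_2)=\int_{\fa_M}c^{(j)}\cdot\varphi,\qquad\text{so that}\qquad
\omega_{r_M}=(-1)^{r_M}v_M
\]
by Lemma \ref{lem:family}. Left translation of $x_1$ or $x_2$ by $M$ multiplies all the $c_P$ by
one exponential. This changes $c^{(j)}\cdot\varphi$ by a sum of derivatives, so it does not change
$\omega_j$. Hence $\omega_j$ is a function on $\cX_M$, and $|\omega_j|\ll\varrho^j$ by
\eqref{eq:moderate}. We define
\begin{align*}
J_M(\gamma,f)&=|D(\gamma)|\int_{(A_M\backslash G)^2}f_1(g_1)f_2(g_2)\,v_M(x_1,x_2)\,dx_1\,dx_2,\\
J_\geom(f)&=\sum_{M\in\cL}\frac{|W^M|}{|W|}(-1)^{r_M}\int_{\Gamma_\el(M)}J_M(\gamma,f)\,d\gamma .
\end{align*}
By Theorem \ref{thm:conv}, $J_\geom$ converges absolutely and is continuous on $\cC(G)\times\cC(G)$.

\begin{lem}\label{lem:weight}
There is $\eta_1>0$ such that, whenever $R:=\ell(x_1)+\ell(x_2)\le\eta_1N$,
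\[
\int_{A_M}u_N(x_1^{-1}ax_2)\,da=\sum_{j=0}^{r_M}N^{\dim\fa_M-j}\omega_j(x_1,x_2)
+O(R^{r_M+1}N^{z-1}).
\]
\end{lem}
\begin{proof}
Let $a\in A_M$, and suppose that $H=H_M(a)$ lies in $\fa_P^+$. We claim that
\begin{equation}\label{eq:shift}
u_N(x_1^{-1}ax_2)=\varphi((H+Y_P)/N).
\end{equation}
Let $Q=LU$ be attached to $H/N$ by Lemma \ref{lem:phi}.(2). By \eqref{eq:star} it contains $P$.
Write $x_1=l_1\bar u_1k_1$ and $x_2=l_2u_2k_2$ according to $G=L\bar UK=LUK$, and put
$l=l_1^{-1}al_2$. Then
\[
k_1\,x_1^{-1}ax_2\,k_2^{-1}=\big[\bar u_1^{-1}(lu_2l^{-1})\bar u_1\big]\cdot l\cdot
\big[l^{-1}\bar u_1^{-1}l\big].
\]
Use a basis of $F^d$ in which $A_M$ is diagonal. For $u\in U$, the nonzero entries of $u-1$ have
weights which are nonempty sums of roots in $U$. Conjugation by $a$ therefore shrinks them by a
factor at most $e^{-\eta N}$. The same holds for $a^{-1}$ and $\bar U$. So both brackets are within
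$e^{CR-\eta N}$ of the identity matrix, and they lie in $K$ if $\eta_1$ is small.

It follows that $u_N(x_1^{-1}ax_2)=\varphi(Y/N)$, where $Y=H_0(m)$ and
$l\in(K\cap L)m(K\cap L)$. By \eqref{eq:cartan} for $L$, we can choose $m\in M_0$ with
$\|Y-H\|\ll R$. Moreover $Y_L=H_L(l)=(H+Y_P)_L$. For small $\eta_1$, both $Y/N$ and $(H+Y_P)/N$
lie in the ball of Lemma \ref{lem:phi}.(2). This proves \eqref{eq:shift}.

By Taylor's formula, \eqref{eq:shift} equals $\sum_{j\le r_M}N^{-j}(c^{(j)}\cdot\varphi)(H/N)$ plus
an error $O((R/N)^{r_M+1})$. The error is nonzero for only $O(N^{\dim\fa_M})$ points $H$ of the
lattice $H_M(A_M)$. Each derivative of the smooth function $c^{(j)}\cdot\varphi$ is $O(R^j)$. So by
Poisson summation its Riemann sum may be replaced by its integral, with an error $R^jO(N^{-\infty})$.
\end{proof}

\begin{thm}\label{thm:geom}
For $f_1,f_2\in C_c^\infty(G)$ there is a polynomial $p$ with $p(0)=J_\geom(f)$ and
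\[
N^{-z}J^N(f)=p(N)+O(N^{-1}).
\]
\end{thm}
\begin{proof}
Apply \eqref{eq:weyl} to \eqref{eq:JN}. This produces the integrals over $\cX_M$ of
$f_1(g_1)f_2(g_2)$ times the left hand side of Lemma \ref{lem:weight}. That left hand side, like
$\omega_j$, is unchanged when $x_i$ is replaced by $a_imx_i$. On the support of the integrand
$\ell(g_1)$ and $\ell(g_2)$ are bounded. So by \eqref{eq:moderate} there is $\eta_2>0$ such that,
for large $N$, Lemma \ref{lem:weight} applies with $R\ll\varrho$ wherever $\nu(\gamma)\le\eta_2N$.
By Theorem \ref{thm:conv} its error term integrates to $O(N^{z-1})$.

The region $\nu(\gamma)>\eta_2N$ contributes $O(N^Ce^{-\kappa\eta_2N})$ to $J^N(f)$, by Theorem
\ref{thm:tail} and \eqref{eq:Xi}. It contributes $O(N^{-\infty})$ to each integral
$\int f_1(g_1)f_2(g_2)\omega_j\,d\mu$, by Theorem \ref{thm:conv}. Hence we can take
\[
p(N)=\sum_{M\in\cL}\frac{|W^M|}{|W|}\sum_{j=0}^{r_M}N^{r_M-j}
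\int_{\cX_M}f_1(g_1)f_2(g_2)\,\omega_j\,d\mu . \qedhere
\]
\end{proof}

\section{The spectral expansion}

\subsection{Normalized matrix coefficients}
Let $\fd=(M,\sigma)$ run through the pairs consisting of $M\in\cL$ and a unitary discrete series
representation $\sigma$ of $M$, up to conjugacy and unitary unramified twists. Put
\[
\Lambda=H_M(M),\qquad T=T^\fd=\Hom(\Lambda,{\rm U}(1)),\qquad\sigma_t=\sigma\otimes(t\circ H_M).
\]
Let $W^\fd$ be the finite group of pairs $w=(\dot w,t_w)\in N_G(M)/M\times T$ with
$\dot w\sigma\cong\sigma_{t_w}$. It acts on $T$ by $wt=t_w\,\dot w(t)$, as in Section
\ref{sec:ext}. The fixed space of $\dot w$ in $\fa_M$ is $\fa_{L(w)}$, where $L(w)\in\cL$ is the
centralizer of a generic fixed point.

Fix a Moy--Prasad subgroup $K_1\subset K$ of positive depth, attached to our special point, under
which $f_1$ and $f_2$ are bi-invariant. It is normal in $K$ and has Iwahori factorizations. All
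constructions below are compatible with shrinking $K_1$. For $P\in\cP(M)$ we realize the unitarily
induced representation $I_P(\sigma_t)$ on functions on $K$. Its space $V_P$ of $K_1$-fixed vectors
is then a finite dimensional Hilbert space independent of $t$. Let $\pi_{P,t}(x)$ be the
compression to $V_P$ of the action of $x\in G$. A \emph{generic} $t$ is one outside a suitable
closed null set. We quote the following results of Harish-Chandra from \cite{Wal}.

\begin{itemize}
\item[(H1)] \cite[\S II.1, \S III.1]{Wal} For $v,v'\in V_P$ we have
$\int_K|\langle(I_P(\sigma,x)v)(k),v'(k)\rangle|\,dk\ll\Xi(x)$. Hence
$\|\pi_{P,t}(x)\|\ll\Xi(x)$, uniformly in $t$.

\item[(H2)] \cite[\S IV.1--3, \S V.2]{Wal} For generic $t$, $I_P(\sigma_t)$ is irreducible. The
standard intertwining operators $\cJ_{P'|P}(t):V_P\to V_{P'}$ are rational in $t$, and
$\cJ_{P''|P}=\cJ_{P''|P'}\cJ_{P'|P}$ if no wall separates $P'$ from both $P$ and $P''$. If $P,P'$
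are adjacent along $\fa_L$, then $\cJ_{P'|P}$ is induced from $L$ and depends on one variable, the
restriction of $t$ to $\Lambda\cap\fa_M^L$. In that case $\cJ_{P'|P}^*\cJ_{P'|P}=1/\mu^L(t)$, for a
bounded function $\mu^L$ on $T$ which is determined by the wall.

\item[(H3)] \cite[Proposition V.1.1]{Wal} Let $Q=LU\in\cF(M_0)$, let $t$ be generic, and let
$\check v$ lie in the contragredient induced representation. The weak constant term along $Q$ of
$\langle\pi_{P,t}(x)v,\check v\rangle$, that is, the part of the normalized constant term with
unitary exponents, is a sum over the conjugates $Q'=s^{-1}Qs=L'U'$ which lie in $\cF(M)$. Here
$s\in N_K(M_0)$. The term of $Q'$ is a constant, independent of $t$, times
\[
l\mapsto\big\langle\pi^{L'}_{P\cap L',t}(s^{-1}ls)\,\iota\cJ_{P^+|P}v,\ \iota\cJ_{P^-|P}\check v\big\rangle .
\]
Here $P^+=(P\cap L')U'$ and $P^-=(P\cap L')\bar U'$, and $\iota v$ is the function
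$k\mapsto v(ks^{-1})$ on $K\cap L'$. Distinct terms belong to inequivalent irreducible
representations of $L$.

\item[(H4)] \cite[\S VII.2, \S VIII.1]{Wal} Only finitely many $\fd$ have $V_P\ne0$. The Plancherel
measure is the sum of the images of the measures $C_\fd\prod_L\mu^L(t)\,dt$ on the tori $T^\fd$,
where $C_\fd>0$ and the product is over the walls. For generic parameters, two representations
$I_P(\sigma_t)$ are equivalent if and only if they come from the same $\fd$ and the same
$W^\fd$-orbit.
\end{itemize}

Let $\cE_P=\Hom(V_{\bar P},V_P)$, with the Hilbert--Schmidt norm. For $A\in\cE_P$ define
\begin{align*}
E_P(t,A,x)&=\tr\big(\pi_{P,t}(x)\,A\,\cJ_{P|\bar P}(t)^{-1}\big),\\
S_{P'|P}(t)A&=\cJ_{P'|P}(t)\,A\,\cJ_{\bar P'|\bar P}(t)^{-1}\ \in\cE_{P'},\\
\hat f(t)A&=\pi_{P,t}(f_2)\,A\,\pi_{\bar P,t}(f_1^\vee),\qquad\text{where }f_1^\vee(g)=f_1(g^{-1}).
\end{align*}
Then $R(f)E_P(t,A,\cdot)=E_P(t,\hat f(t)A,\cdot)$. For generic $t$, the function $E_P(t,A,\cdot)$
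determines $A$.

\begin{lem}\label{lem:S}
The functions $\cJ_{P|\bar P}^{-1}$ and $S_{P'|P}$ are smooth on $T$, and $S_{P'|P}(t)$ is unitary.
For each $w\in W^\fd$ there is a smooth family of unitary operators $w(t)$ on $\cE_P$. These satisfy
\[
E_{P'}(t,S_{P'|P}(t)A,x)=E_P(t,A,x)=E_P(wt,w(t)A,x).
\]
\end{lem}
\begin{proof}
The first equality follows from $\cJ_{P'|\bar P'}=\cJ_{P'|P}\cJ_{P|\bar P'}$ and
$\cJ_{P|\bar P}=\cJ_{P|\bar P'}\cJ_{\bar P'|\bar P}$. It implies $S_{P''|P}=S_{P''|P'}S_{P'|P}$.
For adjacent chambers, (H2) shows that $\cJ_{P'|P}^{-1}$ is bounded and that $S_{P'|P}$ is unitary.
A rational function of one variable which is bounded on the unit circle is smooth there. The
general case follows by taking products.

Choose a representative of $\dot w$ in $K$ and a unitary isomorphism
$\dot w\sigma\cong\sigma_{t_w}$. Transport of structure gives a unitary map
$\cE_P\to\cE_{\dot wP}$, independent of $t$, which turns $E_P(t,\cdot,x)$ into
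$E_{\dot wP}(wt,\cdot,x)$. Let $w(t)$ be this map followed by $S_{P|\dot wP}(wt)$.
\end{proof}

Let $W^\fd$ act on $L^2(T,\cE_P)$ by $(w\phi)(wt)=w(t)\phi(t)$. We form the wave packets
\[
B_P\phi(x)=b_\fd\int_TE_P(t,\phi(t),x)\,dt ,
\]
with a constant $b_\fd>0$. By (H2), $\cJ_{P|\bar P}^{-1}$ is $\prod_L(\mu^L)^{1/2}$ times a unitary
map. Hence (H4) says that, for the right choice of the $b_\fd$, the maps $|W^\fd|^{-1/2}B_P^*$
identify $L^2(K_1\backslash G/K_1)$ with $\bigoplus_\fd L^2(T^\fd,\cE_P)^{W^\fd}$. That is,
\begin{equation}\label{eq:planch}
B_P^*B_P=\sum_{w\in W^\fd}w,\qquad\sum_\fd|W^\fd|^{-1}B_PB_P^*=1,\qquad B_P^*R(f)=\hat fB_P^* .
\end{equation}

Now fix $P_1\in\cP(M)$. We let $\hat f(t)$ and $w(t)$ act on $\cE_{P_1}$, and we write
$S_P=S_{P|P_1}$. By (H2), the operators
\begin{equation}\label{eq:cfamily}
c_P(t,\lambda)=S_P(t)^{-1}S_P(te^{-\lambda}),\qquad P\in\cP(M),\ \lambda\in i\fa_M^*,
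\end{equation}
form a $(G,M)$-family $c(t)$. For $wt=t$ we define the weighted character
\[
J(w,t,f)=\tr\big(\hat f(t)\,w(t)\,c_{L(w)}(t)\big).
\]
A change of $P_1$ conjugates all three operators by the same value of $S$. So $J(w,t,f)$ does not
depend on $P_1$, and by transport of structure it is a function on $T^\fd\q W^\fd$. With the
measure \eqref{eq:measure} we put
\[
J_\spec(f)=\sum_\fd\int_{T^\fd\q W^\fd}(-1)^{r_{L(w)}}J(w,t,f).
\]
This is a finite sum of integrals of continuous functions over compact spaces. By (H1) and
\eqref{eq:Xi}, it is continuous in the $K_1$-bi-invariant Schwartz functions $f_1,f_2$.

\subsection{The position of a wave packet}

\begin{lem}\label{lem:asym}
Let $Q\in\cF(M_0)$ be proper. For each $Q'$ as in {\rm(H3)} choose $P'\in\cP(M)$ with
$P'\subset Q'$. There are $\kappa'>0$ and linear maps
$\iota_{Q'}:\cE_{P'}\to\cE^{L'}_{P'\cap L'}$, independent of $t$, such that
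\begin{multline*}
E_P(t,A,m)=\delta_Q(m)^{1/2}\sum_{Q'}E^{L'}_{P'\cap L'}\big(t,\iota_{Q'}S_{P'|P}(t)A,s^{-1}ms\big)\\
+O\big(\|A\|\,\Xi(m)\,\ell(m)^Ce^{-\kappa'd_Q(Y)}\big)
\end{multline*}
for all $t\in T$ and all $m\in M_0$ for which $Y=H_0(m)$ satisfies $d_Q(Y)>0$.
\end{lem}
\begin{proof}
By continuity we may assume that $t$ is generic. First we show that the sum is the weak constant
term of $E_P(t,A,\cdot)$. The terms in (H3) belong to inequivalent representations, so each of them
depends only on this function. To compute the term of $Q'$ we may therefore replace $(P,A)$ by
$(P',S_{P'|P}(t)A)$. Then $P^+=P'$. For an element $v\otimes\check v$ of
$\cE_{P'}=V_{P'}\otimes\check V_{\bar P'}$, the function $E_{P'}$ is the matrix coefficient of $v$
and $\cJ_{\bar P'|P'}^{-1}\check v$. Now $\cJ_{P^-|P'}\cJ_{\bar P'|P'}^{-1}=\cJ_{\bar P'|P^-}^{-1}$,
which is induced from the inverse of $\cJ^{L'}_{\bar P'\cap L'|P'\cap L'}$. So the term of $Q'$ is
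a constant times $E^{L'}_{P'\cap L'}(t,\iota v\otimes\iota\check v,s^{-1}ms)$. This defines
$\iota_{Q'}$.

Next we estimate the remainder, as in \cite[\S VI.2]{Wal}. Take a minimal parabolic subgroup inside
$Q$ whose closed chamber contains $Y$, and let $M_0^+$ be the inverse image of that chamber in
$M_0$. By the Iwahori factorization of $K_1$, $\pi_{P,t}$ is multiplicative on $M_0^+$. Fix
$a\in A_L$ with $d_Q(H_0(a))>0$, and put $\Theta_t=\delta_Q(a)^{-1/2}\pi_{P,t}(a)$. The nonzero
eigenvalues of $\Theta_t$ are values at $a$ of exponents of the Jacquet module along $Q$. Their
absolute values are at most $1$, by temperedness. They lie in a finite set independent of
$t\in T$, by the geometric lemma.

Let $p_t$ be the spectral projection of $\Theta_t$ for the eigenvalues of absolute value $1$.
Cauchy's formula and the compactness of $T$ give $\|\Theta_t^j(1-p_t)\|\ll\theta^j$ for some
$\theta<1$. Replacing $\pi_{P,t}(m)$ by $\pi_{P,t}(m)p_t$ turns a matrix coefficient into
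$\delta_Q^{1/2}$ times its weak constant term. Write $m=a^jm'$ with $m'\in M_0^+$ and $j$ maximal,
so that $j+1\gg d_Q(Y)$. By (H1) and \eqref{eq:Xi},
\[
\|\pi_{P,t}(m)(1-p_t)\|\ll\Xi(m')\,\delta_Q(a)^{j/2}\theta^j\ll\Xi(m)\,\ell(m)^C\theta^j .
\]
Since $\cJ_{P|\bar P}^{-1}$ is bounded, the lemma follows.
\end{proof}

\begin{lem}\label{lem:packet}
Fix $\phi\in C^\infty(T,\cE_P)$ and $\varepsilon>0$. Let $H\in\Lambda$, $m\in M_0$, $Y=H_0(m)$ and
$R\ge1+\|H\|+\|Y\|$. Then
\[
\Psi:=\int_Tt(-H)\,E_P(t,\phi(t),m)\,dt=\Xi(m)\,O(R^{-\infty})
\]
in each of the following cases:
\begin{enumerate}
\item $\dist(H,WY)\ge\varepsilon R$;
\item $\phi$ is constant, and there is $Q=LU\supset P$ with $d_Q(H)\ge\varepsilon R$,
$d_Q(Y)\ge\varepsilon R$ and $H_L\ne Y_L$.
\end{enumerate}
\end{lem}
\begin{proof}
By (H1) we may assume that $R$ is large.

(1) We use induction on $\dim\fa_0^G$. Let $\varepsilon'>0$ be small in terms of $\varepsilon$.
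Suppose first that $\|Y-Y_G\|\le\varepsilon'R$. In the realization on $K$,
\[
(I_P(\sigma_t,m)v)(k)=t(H_P(km))\,(I_P(\sigma,m)v)(k).
\]
So by (H1), $|\Psi|$ is at most a constant times $\Xi(m)$ times the largest Fourier coefficient of
the smooth function $\phi\,\cJ_{P|\bar P}^{-1}$ at the frequencies $H-H_P(km)$, $k\in K$.
Translating $m$ by $A_G$, we see that $\|H_P(km)-Y_G\|\ll1+\|Y-Y_G\|$. Hence these frequencies have
norm at least $\varepsilon R/2$, and the coefficients are $O(R^{-\infty})$.

Suppose next that $\|Y-Y_G\|>\varepsilon'R$. Then $d_Q(Y)\gg R$ for some maximal proper $Q=LU$.
Apply Lemma \ref{lem:asym}, whose remainder is exponentially small in $R$. The term of $Q'$ gives
$\delta_Q(m)^{1/2}$ times an integral like $\Psi$ for the group $L'$, with the smooth function
$\iota_{Q'}S_{P'|P}\phi$. As $W^{L'}s^{-1}Y\subset WY$, the induction hypothesis applies to it.
Finally $\delta_Q(m)^{1/2}\,\Xi^L(m)\ll\Xi(m)R^C$ by \eqref{eq:Xi}.

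(2) Apply Lemma \ref{lem:asym} to the given $Q$, with $s=1$ and $P'=P$ in the term $Q'=Q$. (If
$Q=G$, that term is $\Psi$ itself and there is nothing else.) In this term, the substitution
$t\mapsto te^\lambda$ with $\lambda\in i\fa_L^*$ multiplies the integrand by $e^{\lambda(Y_L-H_L)}$.
So its integral is zero. If $Q'\ne Q$, then $W^{L'}s^{-1}Y$ lies in $\{d_{Q'}>0\}$. This is
disjoint from $\{d_Q>0\}$, which contains a ball of radius $\gg R$ about $H$. So part (1) for $L'$
disposes of these terms.
\end{proof}

For $H\in\Lambda$ define $e_H:\cE_P\to L^2(T,\cE_P)$ by $(e_HA)(t)=t(-H)A$. The next lemma says
that the wave packets $B_Pe_HA$, with $H$ near the chamber of $P$, are almost eigenfunctions of the
truncation. Let $C_0$ be such that the support of $\varphi$ lies in $\{\|h\|\le C_0-\eta\}$.

\begin{lem}\label{lem:eigen}
If $\dist(H,\fa_P^+)<\eta N/2$ or $\|H\|\ge C_0N$, then
\[
\big\|(u_N-\varphi(H/N))\,B_Pe_H\big\|=O\big((N+\|H\|)^{-\infty}\big).
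\]
\end{lem}
\begin{proof}
Let $\|A\|=1$ and $x=kmk'$. We choose $m\in M_0$ so that $Y=H_0(m)$ is a point of its $W$-orbit
nearest to $H$. Since $K$ normalizes $K_1$, we have $E_P(t,A,x)=E_P(t,A',m)$, where $A'$ has norm
one and is independent of $t$. Put $R=N+\|H\|+\|Y\|$. By \eqref{eq:Xi}, it suffices to show that
$B_Pe_HA(x)=\Xi(x)O(R^{-\infty})$ whenever $\varphi(Y/N)\ne\varphi(H/N)$.

In that situation one of $Y,H$ has norm at most $(C_0-\eta)N$, so $R\ll N+\|Y-H\|$. If
$\|Y-H\|\ge\eta N/2$, then Lemma \ref{lem:packet}.(1) applies. Otherwise $\|H\|<C_0N$ and $R\ll N$.
Then $H/N$ and $Y/N$ lie within $\eta$ of a point $h\in\fa_P^+$. Let $Q=LU$ be attached to $h$ by
Lemma \ref{lem:phi}.(2). It contains $P$, both $d_Q(H)$ and $d_Q(Y)$ are at least $\eta N$, and
$H_L\ne Y_L$. So Lemma \ref{lem:packet}.(2) applies.
\end{proof}

\subsection{Concentration on the extended quotient}

\begin{thm}\label{thm:spec}
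For $f_1,f_2\in C_c^\infty(G)$ there is a polynomial $p$ with $p(0)=J_\spec(f)$ and
\[
N^{-z}J^N(f)=p(N)+O(N^{-1}).
\]
\end{thm}
\begin{proof}
Write $B=B_{P_1}$. The operator $u_N$ has finite rank on $L^2(K_1\backslash G/K_1)$, so
\eqref{eq:planch} gives
\begin{equation}\label{eq:trace}
J^N(f)=\sum_\fd\frac{1}{|W^\fd|}\sum_{H\in\Lambda}\tr\big(e_H^*\,\hat f\,B^*u_NB\,e_H\big).
\end{equation}
Fix $\fd$ and put $n=\dim\fa_M$. Given $H\in\Lambda$, choose $P$ with $H\in\fa_P^+$. Expand
$S_P(t)=\sum_{Z\in\Lambda}t(-Z)\hat S_P(Z)$; the coefficients decrease rapidly. By Lemma
\ref{lem:S} we have $B=B_PS_P$, and so
\[
Be_H=\sum\nolimits_ZB_P\,e_{H+Z}\,\hat S_P(Z).
\]
Lemma \ref{lem:eigen} applies to $H+Z$ unless $\|Z\|\ge\eta N/2$ and $\|H+Z\|<C_0N$. In that
exceptional case $\|Z\|\gg N+\|H\|$, and we use the decay of $\hat S_P$ instead. Thus
\[
u_NBe_HA=B\big[t\mapsto t(-H)\,a_N(t,H)A\big]+\|A\|\,O\big((N+\|H\|)^{-\infty}\big),
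\]
where
\[
a_N(t,H)=S_P(t)^{-1}\sum\nolimits_Z\varphi((H+Z)/N)\,t(-Z)\,\hat S_P(Z).
\]

Expand $\varphi$ about $H/N$ to order $n$. For each $Z$ the remainder is $O((\|Z\|/N)^{n+1})$. It
vanishes unless $H/N$ or $(H+Z)/N$ lies in the support of $\varphi$, which happens for $O(N^n)$
points $H$. The family \eqref{eq:cfamily} is
$c_P(t,\lambda)=S_P(t)^{-1}\sum_Ze^{\lambda(Z)}t(-Z)\hat S_P(Z)$. Therefore
\[
\sum_{H\in\Lambda}\ \sup_t\Big\|a_N(t,H)-\sum_{j=0}^nN^{-j}\big(c^{(j)}(t)\cdot\varphi\big)(H/N)\Big\|
=O(N^{-1}).
\]
We insert this in \eqref{eq:trace} and use $B^*B=\sum_ww$. Up to $O(N^{-1})$, the sum over $H$ in
\eqref{eq:trace} becomes
\[
\sum_{w\in W^\fd}\sum_{j=0}^nN^{-j}\sum_{H\in\Lambda}\int_T(wt)(H)\,t(-H)\,
\tr\Big(\hat f(wt)\,w(t)\,\big(c^{(j)}(t)\cdot\varphi\big)(H/N)\Big)dt .
\]
The scalar polynomial families of degree $j$ form a finite dimensional space. So the trace here is
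a finite sum of products $b(t)\psi(H/N)$ with $b$ smooth. By Lemma \ref{lem:family}, each $\psi$
satisfies the hypothesis of Lemma \ref{lem:fixed}. With $L=L(w)$, the term $(w,j)$ therefore equals
\[
\frac{N^{z+r_L-j}}{d(w)}\int_{T^w}\tr\Big(\hat f(t)\,w(t)\int_{\fa_L}c^{(j)}(t)\cdot\varphi\Big)d_wt
+O(N^{-\infty}).
\]
The terms with $j>r_L$ are $O(N^{z-1})$, and those with $j\le r_L$ make up $N^zp(N)$. For $j=r_L$
the inner integral is $(-1)^{r_L}c_L(t)$, by Lemma \ref{lem:family}. In view of
\eqref{eq:measure}, this gives $p(0)=J_\spec(f)$.
\end{proof}

\section{Trace formula and orthogonality relations}

\begin{thm}\label{thm:main}
Let $G$ be a connected reductive group over a non-archimedean local field of any characteristic.
For all $f_1,f_2\in\cC(G)$,
\[
\sum_{M\in\cL}\frac{|W^M|}{|W|}(-1)^{r_M}\int_{\Gamma_\el(M)}J_M(\gamma,f)\,d\gamma
=\sum_\fd\int_{T^\fd\q W^\fd}(-1)^{r_{L(w)}}J(w,t,f).
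\]
Both sides converge absolutely.
\end{thm}
\begin{proof}
For $f_1,f_2\in C_c^\infty(G)$, the polynomials in Theorems \ref{thm:geom} and \ref{thm:spec}
differ by $O(N^{-1})$. So they are equal, and $J_\geom(f)=J_\spec(f)$. For each $K_1$, both sides
are absolutely convergent and continuous on the $K_1$-bi-invariant Schwartz functions, by Theorem
\ref{thm:conv} and (H1). The compactly supported functions are dense in that space.
\end{proof}

The signs can be checked for $G={\rm PGL}_2(F)$, with $\vol(K)=1$ and $f_1=f_2=1_K$. Identify
$\Lambda$ with $\Z\subset\R$. Then $J^N(f)=\sum_{n\ge0}\varphi(n/N)$, whose constant term is $1/2$.
Only the unramified principal series contributes to $J_\spec(f)$. If $q$ is the cardinality of the
residue field, then on $K$-fixed vectors
\[
S_{\bar P|P}(t)=-t^{-2}\,\frac{1-q^{-1}t^2}{1-q^{-1}t^{-2}} .
\]
The extended quotient consists of an interval and two points. The interval contributes $1$, because
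this function has winding number $-2$. Each point contributes $-1/4$.

In every characteristic, the character of an irreducible representation $\pi$ is given on $G_\rs$
by a locally constant function $\Theta_\pi$, see \cite{HC2}. The next result is classical in
characteristic zero \cite{Clo}, and for general linear groups in positive characteristic it is the
subject of \cite{Bad}.

\begin{cor}\label{cor:orth}
Suppose that $G$ has compact centre, and let $\pi,\pi'$ be discrete series representations of $G$.
Then
\[
\int_{\Gamma_\el(G)}|D(\gamma)|\,\Theta_\pi(\gamma)\overline{\Theta_{\pi'}(\gamma)}\,d\gamma
=\begin{cases}1&\text{if }\pi\cong\pi',\\0&\text{otherwise,}\end{cases}
\]
and the integral converges absolutely.
\end{cor}
\begin{proof}
Let $v$ be a smooth unit vector of $\pi$, and let $f_\pi(g)$ be the formal degree of $\pi$ times
$\langle\pi(g)v,v\rangle$. By Harish-Chandra's theory, $f_\pi$ is a cusp form in $\cC(G)$: its
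translates have integral zero over the unipotent radical of each proper parabolic subgroup. So
$f_\pi^\vee$ annihilates $I_P(\sigma_t)$ for $P\neq G$. By Schur orthogonality, the spectral side
for the pair $(f_\pi,f_2)$ is $\tr\,\pi(f_2)$.

First let $f_2$ have compact support in the open set of regular elliptic elements. Then only $M=G$
contributes to the geometric side. Theorem \ref{thm:main} and the Weyl integration formula give
\begin{equation}\label{eq:char}
\Theta_\pi(\gamma)=\int_Gf_\pi(x^{-1}\gamma x)\,dx\qquad\text{for almost all }\gamma\in\Gamma_\el(G).
\end{equation}

Now take $f=(f_\pi,\overline{f_{\pi'}})$. The spectral side is $1$ if $\pi\cong\pi'$ and $0$
otherwise. By \eqref{eq:char}, the term $M=G$ of the geometric side is the integral in the
corollary. It remains to show that $J_M(\gamma,f)=0$ for $M\ne G$ and almost all $\gamma$.

The product formula for $(G,M)$-families \cite[Lemma 6.3]{Art1} gives
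\[
v_M(x_1,x_2)=\sum\nolimits_{Q\in\cF(M)}v_M^Q(x_1)\,v'_Q(x_2),\qquad v'_G=1 .
\]
For $Q=LU$, $v_M^Q(x_1)$ is the constant attached to the $(L,M)$-family
$(e^{-\lambda(H_{\bar P}(x_1))})_{P\subset Q}$. It is invariant under $M\bar U$ on the left and
under $K$ on the right. It is $O(\varrho^{r_M})$ by \eqref{eq:moderate}, so Theorem \ref{thm:conv}
allows us to integrate over $x_1$ term by term.

Write $x_1=l\bar uk$ and $\gamma'=l^{-1}\gamma l$. Since $\gamma'$ is regular,
$\bar u\mapsto\gamma'^{-1}\bar u^{-1}\gamma'\bar u$ is a bijection of $\bar U$ with constant
Jacobian. As $f_\pi$ is a cusp form, the terms with $Q\ne G$ vanish. The term $Q=G$ contains as a
factor the ordinary orbital integral of $\overline{f_{\pi'}}$ at $\gamma$. This vanishes by the
same change of variables, for any $P\in\cP(M)$.
\end{proof}

\begin{thebibliography}{AAGKS2}
\bibitem[AAGKS1]{AAGKS1} A. Aizenbud, N. Avni, D. Gourevitch, D. Kazhdan, E. Sayag,
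A proof of Harish-Chandra's integrability theorem for cuspidal representations of
${\rm GL}_n(\mathbb F_\ell((t)))$, arXiv:2606.14279.
\bibitem[AAGKS2]{AAGKS2} A. Aizenbud, N. Avni, D. Gourevitch, D. Kazhdan, E. Sayag,
Push forwards of smooth measures on the unitary group in odd characteristic under the Chevalley
map are almost bounded, arXiv:2610.41630.
\bibitem[AGKS1]{AGKS1} A. Aizenbud, D. Gourevitch, D. Kazhdan, E. Sayag,
On Harish-Chandra's integrability theorem in positive characteristic, with an appendix by
I. Glazer and Y. Hendel, arXiv:2602.16389.
\bibitem[AGKS2]{AGKS2} A. Aizenbud, D. Gourevitch, D. Kazhdan, E. Sayag,
Orbital integral bounds the character for cuspidal representations of
${\rm GL}_n(\mathbb F_\ell((t)))$, arXiv:2602.16393.
\bibitem[Art1]{Art1} J. Arthur, The trace formula in invariant form,
Ann. of Math. {\bf 114} (1981), 1--74.
\bibitem[Art2]{Art2} J. Arthur, A local trace formula,
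Publ. Math. IH\'ES {\bf 73} (1991), 5--96.
\bibitem[ABPS]{ABPS} A.-M. Aubert, P. Baum, R. Plymen, M. Solleveld,
Geometric structure for the principal series of a split reductive $p$-adic group with connected
centre, J. Noncommut. Geom. {\bf 10} (2016), 663--680.
\bibitem[Bad]{Bad} A.I. Badulescu, Orthogonalit\'e des caract\`eres pour ${\rm GL}_n$ sur un corps
local de caract\'eristique non nulle, Manuscripta Math. {\bf 101} (2000), 49--70.
\bibitem[Bri]{Bri} M. Brion, The structure of the polytope algebra,
T\^ohoku Math. J. {\bf 49} (1997), 1--32.
\bibitem[Clo]{Clo} L. Clozel, Invariant harmonic analysis on the Schwartz space of a reductive
$p$-adic group, in: \emph{Harmonic analysis on reductive groups}, Progr. Math. {\bf 101},
Birkh\"auser, 1991.
\bibitem[CGH]{CGH} R. Cluckers, J. Gordon, I. Halupczok, Local integrability results in harmonic
analysis on reductive groups in large positive characteristic,
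Ann. Sci. \'Ec. Norm. Sup. {\bf 47} (2014), 1163--1195.
\bibitem[ElGo]{ElGo} E. Ellers, N. Gordeev, Intersection of conjugacy classes with Bruhat cells in
Chevalley groups, Pacific J. Math. {\bf 214} (2004), 245--261.
\bibitem[HC1]{HC1} Harish-Chandra, \emph{Harmonic analysis on reductive $p$-adic groups},
notes by G. van Dijk, Lecture Notes in Math. {\bf 162}, Springer, 1970.
\bibitem[HC2]{HC2} Harish-Chandra, A submersion principle and its applications,
Proc. Indian Acad. Sci. Math. Sci. {\bf 90} (1981), 95--102.
\bibitem[Her]{Her} C. Herz, Sur le ph\'enom\`ene de Kunze--Stein,
C. R. Acad. Sci. Paris S\'er. A {\bf 271} (1970), 491--493.
\bibitem[Igu]{Igu} J. Igusa, \emph{An introduction to the theory of local zeta functions},
Amer. Math. Soc. and International Press, 2000.
\bibitem[Kot]{Kot} R. Kottwitz, Harmonic analysis on reductive $p$-adic groups and Lie algebras,
Clay Math. Proc. {\bf 4} (2005), 393--522.
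\bibitem[SaVe]{SaVe} Y. Sakellaridis, A. Venkatesh, \emph{Periods and harmonic analysis on spherical
varieties}, Ast\'erisque {\bf 396}, 2017.
\bibitem[Tsa]{Tsa} C.-C. Tsai, On local integrability results for $p$-adic reductive groups,
arXiv:2604.15079.
\bibitem[Wal]{Wal} J.-L. Waldspurger, La formule de Plancherel pour les groupes $p$-adiques
(d'apr\`es Harish-Chandra), J. Inst. Math. Jussieu {\bf 2} (2003), 235--333.
\end{thebibliography}
\end{document}
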